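\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{corintro}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\define}{\textit}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ad}[1]{\mathrm{ad}_{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{The conjugacy problem for automorphisms of torsion-free hyperbolic groups}
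\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the conjugacy problem in $\Out(F_n)$ and $\Aut(F_n)$, and more generally in $\Out(K)$ and $\Aut(K)$ for every torsion-free hyperbolic group $K$. This removes the residual finiteness assumption and all four algorithmic hypotheses from a reduction theorem of Dahmani and Touikan. The result follows from a solution of the fibre-and-orientation-preserving mixed Whitehead problem in all mapping tori of such groups.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{Context and problem}

Whether conjugacy is decidable in $\Out(F_n)$ is a long-standing question (see \cite[Question 27]{BV}, where an unpublished outline by Lustig is also discussed). Algorithms are known for irreducible automorphisms \cite{Se,Los}, atoroidal automorphisms \cite{D}, Dehn twists and their roots \cite{CL,KLV}, unipotent polynomially growing automorphisms \cite{FH}, and in rank three \cite{DFMT}.

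Dahmani and Touikan \cite{DT} considered the problem for a torsion-free hyperbolic group $K$. The mapping torus of an automorphism of $K$ is hyperbolic relative to the mapping tori of its maximal polynomially growing subgroups. They proved that conjugacy is decidable in a class of outer automorphisms if $K$ is residually finite and if these peripheral groups, and certain of their subgroups, satisfy four conditions. The conditions are algorithmic tractability (which includes effective coherence), a solvable fibre-and-orientation-preserving isomorphism problem, congruences that effectively separate torsion, and a solvable mixed Whitehead problem. For free groups this criterion has since been applied when the polynomial part is unipotent linear \cite{DT23} or non-growing \cite{Bar}.

\subsubsection*{Main result}

We show that the conclusion holds for all automorphisms, with none of these assumptions.

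\begin{mainthm}\label{thm:A}
There is an algorithm that, given a presentation of a torsion-free hyperbolic group $K$ and two automorphisms of $K$, decides whether they are conjugate in $\Out(K)$, and whether they are conjugate in $\Aut(K)$.

In particular, $\Out(F_n)$ and $\Aut(F_n)$ have solvable conjugacy problem for every $n$.
\end{mainthm}

Dropping residual finiteness matters, since a torsion-free hyperbolic group without this property has recently been announced \cite{OAI}. Theorem \ref{thm:A} is a special case of a statement about mapping tori. An isomorphism $K\rtimes\langle t\rangle\to K'\rtimes\langle t'\rangle$ \define{preserves fibre and orientation} if it maps $K$ onto $K'$ and $t$ into $K't'$.

\begin{mainthm}\label{thm:B}
There is an algorithm that, given mapping tori $G$ and $G'$ of automorphisms of torsion-free hyperbolic groups, and finite tuples $\bh_1,\dots,\bh_k$ in $G$ and $\bh'_1,\dots,\bh'_k$ in $G'$, decides whether some isomorphism $G\to G'$ preserving fibre and orientation sends each $\bh_i$ to a conjugate of $\bh_i'$.
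\end{mainthm}

We do not treat hyperbolic groups with torsion, and we obtain no bound on the running time.

\subsubsection*{Applications}

Applied with both orientations, Theorem \ref{thm:B} proves the conjecture of \cite{DT23} on the mixed Whitehead problem in unipotent polynomial suspensions of free groups. Here are two more consequences.

\begin{corintro}
The simultaneous conjugacy problem is uniformly solvable in the groups $K\rtimes\Z$ with $K$ torsion-free hyperbolic. The isomorphism problem is solvable among those of these groups whose first Betti number is one.
\end{corintro}

For the first assertion, take $G=G'$ and let $\bh_1=\bh_1'$ generate $G$, which forces the isomorphism to be inner. For the second, note that the fibre is unique. For single elements, the case of free $K$ is in \cite{BMMV}, and for one-ended $K$ see \cite{Mar}.

\subsubsection*{On the proof}

The overall plan is that of \cite{Se,D,DT}. One cuts the mapping torus along its JSJ decomposition, lists the possible maps on the rigid vertex groups, solves a Whitehead problem in the peripheral vertex groups, and controls the fibre by linear equations. (A reduction to peripheral subgroups also appears in the recent preprint \cite{OR} on one-relator groups.) We carry out the two middle steps differently.

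For the rigid vertex groups, we replace Dehn fillings by an effective form of the Bestvina--Paulin argument \cite{Be,Pau,BS,GL15}. An action on an $\R$-tree with elementary arc stabilisers is a solution of an enumerable list of piecewise linear inequalities. If there is no such action, then by compactness finitely many of the inequalities are inconsistent, even with a small error. These can be found, and the error gives a bound on all isomorphisms. The argument uses no finite quotients and no presentations of edge groups.

For the peripheral groups, we construct a canonical hierarchy of acylindrical splittings. For free fibres such splittings are known in various forms: see \cite{CL,AM,DT23} for linear growth and \cite{Mac,Ha,KV} for higher degree. Related work on centralisers in $\Out(F_n)$ is in \cite{AGHW}. The difficulty is to find a problem that passes from a group to its vertex groups. We enlarge the mixed Whitehead problem by allowing the requirement that two conjugators differ by an element of a given abelian subgroup. We then compute all possible values of these differences, and of the images of the conjugators in $\Z$, as a set definable in Presburger arithmetic. The induction starts from Dahmani and Guirardel's theorem on hyperbolic groups \cite{DG}. Its first step is close in spirit to the treatment of double cosets in \cite{DT23}.

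\section{Preliminaries}

We write $\ad g(x)=gxg^{-1}$. Tuples are finite. A tuple is called trivial, elliptic, parabolic, and so on, if the subgroup it generates is. A property is \define{semi-decidable} if some algorithm halts exactly on the inputs that have it.

\subsection{Tori and slopes}

A \define{torus} is a group $G$ with a non-zero homomorphism $\chi:G\to\Z$ whose kernel $K_G$, the \define{fibre}, is torsion-free hyperbolic (possibly trivial or infinite cyclic). We do not require $\chi$ to be onto. We call $\chi(g)$ the \define{height} of $g$. An element or subgroup is \define{transverse} if $\chi$ does not vanish on it. \emph{Isomorphisms between tori are always required to preserve heights.}

We have $G=K_G\rtimes\langle t\rangle$ with $\chi(t)>0$, and $\ad t|_{K_G}$ is the \define{monodromy}. A torus is given to an algorithm by a presentation of $K_G$, the monodromy and $\chi(t)$. Any finite presentation of $G$, with the heights of the generators, can be brought to this form by enumeration, since hyperbolicity is semi-decidable \cite{Pap}. The word problem in tori is uniformly solvable.

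A \define{subtorus} of $G$ is a transverse subgroup $H$ such that $K_H=H\cap K_G$ is quasiconvex in $K_G$. Recall that quasiconvex subgroups are hyperbolic, are stable under finite intersections, and have finite index in their normalisers when infinite \cite[III.$\Gamma$]{BH}. Quasiconvexity is semi-decidable, and presentations of quasiconvex subgroups can be computed \cite{Ka}. So the subtori of $G$ can be enumerated, with presentations.

A torus is cyclic exactly when its fibre is trivial. It is \define{flat} if its fibre is infinite cyclic, so that it is $\Z^2$ or the Klein bottle group. It is \define{periodic} if it has a transverse central element. Cyclic and flat tori are periodic, and the other periodic tori are called \define{Seifert}.

A \define{slope} of $G$ is a commensurability class $\sigma$ of transverse cyclic subgroups $\langle s\rangle$. A subgroup \define{carries} $\sigma$ if it contains a member of $\sigma$. Conjugation preserves heights, so the stabiliser $N_G(\sigma)$ of $\sigma$ consists of the elements that commute with a non-zero power of $s$. If $G=N_G(\sigma)$, then $G$ is periodic, because it is finitely generated. The centre of a Seifert torus is cyclic and transverse, and defines its \define{central slope}.

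\begin{lem}\label{lem:basic}
\begin{enumerate}[(1)]
\item In any torus, the commensurator of a flat subtorus is flat, and two flat subtori whose fibres meet non-trivially are commensurable.
\item If $V$ is flat, or if $V$ is Seifert and $\sigma$ is not its central slope, then $N_V(\sigma)$ is flat.
\item Subtori of periodic tori are periodic.
\end{enumerate}
\end{lem}

\begin{proof}
If $w\ne1$ is in the fibre, the commensurator of $\langle w\rangle$ meets the fibre in a cyclic group. This gives (1).

Let $z$ be central and transverse in $V$. Every transverse $s\in V$ satisfies $s^k=z^jw$ with $j,k\neq0$ and $w\in K_V$. If $V$ is Seifert and the slope $\sigma$ of $s$ is not central, then $w\neq1$, and $N_V(\sigma)$ contains $\langle z,w\rangle$ and commensurates $\langle w\rangle$. If $V$ is flat, then $N_V(\sigma)$ contains an abelian subgroup of index at most two in $V$. This gives (2).

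Finally, let $s$ lie in a non-cyclic subtorus $H$. Then $w$ normalises $K_H$, so a non-zero power of $w$ lies in $K_H$. Hence a non-zero power of $z$ lies in $H$.
\end{proof}

\subsection{Trees and levels}

Apart from $\R$-trees, our trees are simplicial, with a cocompact action without inversions. A tree for a torus $G$ is \define{small} if its edge stabilisers are cyclic or flat subtori, and \define{thin} if they are cyclic subtori. A point is a thin tree. The fibre acts cocompactly on a small tree, with cyclic or trivial edge stabilisers. By \cite[Proposition 1.2]{Bo}, the vertex stabilisers $G_v$ are therefore subtori.

\begin{lem}\label{lem:sub}
Let $T$ be a small $G$-tree, and $H$ a subtorus that is not elliptic. Assume that $T$ is thin or that $H$ is not flat. Then $T$ has an $H$-invariant subtree that is a small $H$-tree, and is thin if $T$ is.
\end{lem}

\begin{proof}[Proof, for non-cyclic $H$]
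We state and use the lemma only for non-cyclic $H$. If $K_H$ were elliptic, its fixed set would be $H$-invariant, hence would contain an edge. This contradicts the assumption. So $K_H$ has a minimal subtree. This subtree is $H$-invariant and $K_H$-cocompact, so the stabilisers in $H$ of its edges are transverse.
\end{proof}

We define classes of tori $\calL_0\subset\calL_1\subset\cdots$ as follows.
\begin{itemize}
\item $\calL_0$ consists of the periodic tori.
\item $\calL_1$ consists of the tori that have a small tree with vertex stabilisers in $\calL_0$.
\item For $m\geq1$, $\calL_{m+1}$ consists of the tori that have a thin tree with vertex stabilisers in $\calL_m$.
\end{itemize}
The \define{level} of $G$ is the least $m$ with $G\in\calL_m$, if there is one. By Lemmas \ref{lem:basic}(3) and \ref{lem:sub} and induction, each $\calL_m$ is closed under taking subtori.

\begin{lem}\label{lem:chain}
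A torus $H$ of level $m\geq1$ has a non-empty conjugation-invariant family of non-cyclic subtori in $\calL_{m-1}$ with the following property. Any two members are joined by a finite sequence of members in which consecutive terms share a transverse element.
\end{lem}

\begin{proof}
Take the non-cyclic vertex stabilisers of a tree showing that $H\in\calL_m$. If there were none, all stabilisers would have the same slope and $H$ would be periodic. If the interior vertices of a segment have cyclic stabilisers, then its edge stabilisers are commensurable, so a transverse element fixes the segment.
\end{proof}

\subsection{Systems and their profiles}\label{sec:systems}

A \define{system} between tori $G$ and $G'$ has as unknowns an isomorphism $\theta:G\to G'$ and finitely many elements $\gamma_i\in G'$, $i\in I$. It consists of finitely many conditions of two kinds.
\begin{itemize}
\item An \define{equation} has the form $\theta(a)=\gamma_i\,a'\,\gamma_j^{-1}$, where $a\in G$ and $a'\in G'$ are given.
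\item A \define{twist condition} has the form
\[
\theta(\ba)=\gamma_i\,\ba'\,\gamma_i^{-1}=\gamma_j\,\ba'\,\gamma_j^{-1},\qquad \gamma_i^{-1}\gamma_j\in A',
\]
where $\ba$ is a given tuple in $G$, and $\ba'$ is a given basis of a transverse free abelian subgroup $A'\le G'$. We call $\gamma_i^{-1}\gamma_j$ its \define{value}.
\end{itemize}
The \define{profile} of a solution is the integer vector formed by the heights $\chi(\gamma_i)$ and the coordinates of the values of the twist conditions. To \define{solve} a system means to compute a formula of Presburger arithmetic that defines the set of profiles of all its solutions. Such sets are effectively closed under Boolean operations and projections, and their emptiness is decidable.

\begin{remark}\label{rem:elim}
The \define{graph} of a system has vertex set $I$ and one edge for each equation. Suppose that a component is involved in no twist condition. The equations along a spanning tree, written $\gamma_j=\theta(a)^{-1}\gamma_ia'$, eliminate all its unknowns except one, say $\gamma$. The remaining equations take the form $\theta(\bh)=\gamma\bh'\gamma^{-1}$, and the eliminated heights differ from $\chi(\gamma)$ by known constants.
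\end{remark}

\subsection{Results from the literature}

\begin{thm}[{\cite[Theorem 4]{DG}}]\label{thm:DG}
Given hyperbolic groups $\Lambda,\Lambda'$, possibly with torsion, and tuples $\bh_1,\dots,\bh_k$ in $\Lambda$ and $\bh'_1,\dots,\bh'_k$ in $\Lambda'$, one can decide whether some isomorphism sends each $\bh_i$ to a conjugate of $\bh'_i$. One can compute a finite generating set of the group of automorphisms of $\Lambda$ that send each $\bh_i$ to a conjugate of itself.
\end{thm}

We also use standard algorithms in hyperbolic groups (see \cite[III.$\Gamma$]{BH} and \cite[\S2.3]{DG}). One can compute the centraliser of a tuple, and the maximal virtually cyclic subgroup containing an element of infinite order. One can decide whether an element belongs to, or is conjugate into, a given virtually cyclic subgroup.

An element of $K$ \define{grows polynomially} under $\alpha\in\Aut(K)$ if the conjugacy length of its $n$-th iterate is bounded by a polynomial in $n$.

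\begin{thm}[{\cite[Theorems 1.1 and 1.2]{DK}}]\label{thm:DK}
Every torus is hyperbolic relative to a finite, possibly empty, family of non-cyclic subtori whose fibres consist of elements that grow polynomially under the monodromy.
\end{thm}

Let $G$ be finitely generated, torsion-free, and hyperbolic relative to a finite family $\calP$ of finitely generated subgroups. A subgroup is \define{parabolic} if it is trivial or conjugate into a member of $\calP$. It is \define{elementary} if it is cyclic or parabolic. Each non-trivial element lies in a unique maximal elementary subgroup, which is malnormal. Non-parabolic subgroups contain loxodromic elements. One may add finitely many pairwise non-conjugate maximal loxodromic cyclic subgroups to $\calP$ without losing relative hyperbolicity \cite{Os}.

Let $\calH$ be another finite family of finitely generated subgroups. Call a tree or an $\R$-tree \define{admissible} if its arc stabilisers are elementary and each member of $\calP\cup\calH$ fixes a point. A subgroup is \define{universally elliptic} if it is elliptic in every admissible simplicial tree.

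\begin{thm}[{\cite[Section 9]{GL15}}]\label{thm:Rips}
If $G$ has an admissible $\R$-tree with no global fixed point, then it has an admissible simplicial tree with no global fixed point.
\end{thm}

\begin{thm}[{\cite[Section 3]{GL15}, see also \cite{GL17}}]\label{thm:JSJ}
If $G$ is one-ended and non-elementary, it has a minimal admissible bipartite tree $J$, the JSJ tree, with finitely generated edge and vertex stabilisers, such that the following hold.
\begin{itemize}
\item The stabilisers of the black vertices are distinct maximal elementary subgroups.
\item The stabiliser of a white vertex is non-elementary. It is either universally elliptic, or the fundamental group of a compact hyperbolic surface with cyclic incident edge groups.
\item The stabiliser of a white vertex is hyperbolic relative to representatives of its non-trivial intersections with maximal parabolic subgroups.
\end{itemize}
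\end{thm}

\section{The main result}

\subsection{General statement}

\begin{thm}\label{thm:main}
Given tori $G,G'$ and lists of tuples $\calH=(\bh_1,\dots,\bh_k)$ in $G$ and $\calH'=(\bh'_1,\dots,\bh'_k)$ in $G'$, one can decide whether there is an isomorphism $(G,\calH)\to(G',\calH')$, that is, an isomorphism of tori sending each $\bh_i$ to a conjugate of $\bh'_i$.
\end{thm}

Theorem \ref{thm:B} is the case $\chi(t)=\chi(t')=1$. To deduce Theorem \ref{thm:A}, recall that $\alpha$ and $\beta$ are conjugate in $\Out(K)$ if and only if the tori $K\rtimes_\alpha\langle t\rangle$ and $K\rtimes_\beta\langle t'\rangle$ are isomorphic. They are conjugate in $\Aut(K)$ if and only if some isomorphism sends $t$ to $t'$, or equivalently to a conjugate of $t'$.

In this section we derive Theorem \ref{thm:main} from the following result. It is proved in Section \ref{sec:poly}, independently of the present section.

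\begin{thm}\label{thm:poly}
\begin{enumerate}[(1)]
\item If every element of the fibre of a torus grows polynomially under the monodromy, then the torus has finite level.
\item Having finite level is semi-decidable.
\item There is an algorithm that solves all systems between tori of finite level.
\end{enumerate}
\end{thm}

\subsection{Peripheral structures and cusped spaces}

A \define{peripheral structure} of a torus $G$ is a finite family of subtori of finite level relative to which $G$ is hyperbolic.

\begin{lem}\label{lem:periph}
Every torus has a peripheral structure $\calP_0$ with no cyclic member. In any peripheral structure, the conjugates of the non-cyclic members are exactly the maximal non-cyclic subtori of finite level.
\end{lem}

In particular, being elementary does not depend on the peripheral structure, and is preserved by isomorphisms.

\begin{proof}
Conjugacy length in a quasiconvex subgroup is comparable to conjugacy length in the ambient hyperbolic group. So the first assertion follows from Theorems \ref{thm:DK} and \ref{thm:poly}(1).

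For the second, it suffices to show that every non-cyclic subtorus $H$ of finite level is parabolic. If $H$ has a non-trivial central element, then by malnormality $H$ lies in the maximal elementary subgroup containing this element. If $H$ has positive level, then by induction all members of the family in Lemma \ref{lem:chain} lie in one maximal parabolic subgroup. This subgroup is normalised by $H$, so it contains $H$.
\end{proof}

Let $X$ be the cusped space of $(G,\calP)$ in the sense of \cite{GM}. It is obtained from a Cayley graph by attaching a combinatorial horoball to each left coset of each member of $\calP$. It is a locally finite graph on which $G$ acts freely, and its balls can be computed using the word problem. It is hyperbolic if and only if $G$ is hyperbolic relative to $\calP$. We use the four-point definition of $\delta$-hyperbolicity.

The \define{depth} of a point is its distance to the Cayley graph. An element that moves a point by less than its depth preserves the horoball containing it. Hence a point moved at most $D$ by each entry of a non-parabolic tuple has depth at most $D$. We also recall that the stable translation length satisfies
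\begin{equation}\label{eq:stable}
\|g\|\geq d(x,g^2x)-d(x,gx)-2\delta
\end{equation}
for every $x$ (see \cite[Chapter 9]{CDP}).

\begin{lem}\label{lem:cusp}
Being a peripheral structure is semi-decidable for a finite family of subtori. Given a peripheral structure, one can
\begin{enumerate}[(1)]
\item compute a hyperbolicity constant $\delta$ of $X$;
\item decide whether a tuple is parabolic, and whether it is elementary;
\item decide whether two non-parabolic tuples are conjugate.
\end{enumerate}
\end{lem}

\begin{proof}
Finite level is semi-decidable by Theorem \ref{thm:poly}(2). Every loop in $X$ can be pushed into the Cayley graph across loops of length at most five. So $\pi_1(X)$ is normally generated by loops of a known length. The Cartan--Hadamard theorem \cite[Theorem A.1]{Cou} then gives computable functions $r(\delta)$ and $\delta'(\delta)$ such that $X$ is $\delta'(\delta)$-hyperbolic if all balls of radius $r(\delta)$ are $\delta$-hyperbolic. Horoballs are $\delta_0$-hyperbolic for a universal $\delta_0$ \cite{GM}. For $\delta\ge\delta_0$ it is therefore enough to inspect the balls centred at depth at most $3r(\delta)$, which reduces to a finite check. Trying increasing values of $\delta$ proves the first assertion and (1).

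For (2), search both for a conjugate of the tuple in a member of $\calP$, and for an element of the subgroup it generates for which the right side of \eqref{eq:stable} is positive. For a non-trivial tuple exactly one search succeeds. A tuple is elementary if and only if it is parabolic or its entries commute.

For (3), suppose that $\bg$ and $k^{-1}\bg k$ both move the vertex $1$ by at most $D$. Then $\bg$ moves each point of a geodesic $[1,k]$ by at most a computable $D'$, so the geodesic stays at depth at most $D'$. Thus there are $k_0=1,k_1,\dots,k_n=k$ in $G$ with $d(k_i,k_{i+1})\le 2D'+1$, such that each $k_i^{-1}\bg k_i$ moves $1$ by at most $3D'$. Conjugacy is therefore a connectivity question in a computable finite graph.
\end{proof}

\begin{lem}\label{lem:margulis}
Let $g,h\in G$ generate a non-elementary subgroup.
\begin{enumerate}[(1)]
\item Let $\langle g,h\rangle$ act on an $\R$-tree with elementary arc stabilisers. If $g$ and $h$ move two points $x,y$ by at most $r$, then $d(x,y)\le C_0r$, where $C_0$ is universal.
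\item If $g$ and $h$ move two points $x,y\in X$ by at most $r$, then $d(x,y)\le C_X(1+r)$, where $C_X$ is computable and depends only on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the usual commutator estimate (see \cite{Pau}). There is a universal $c\geq1$ with the following property. If isometries $a,b$ of a geodesic $\delta$-hyperbolic space move $x$ and $y$ by at most $r$, and $d(x,y)>c(r+\delta)$, then $[a,b]$ moves each point of the middle third of $[x,y]$ by at most $c\delta$. Indeed, away from its ends, $a$ and $b$ act on this segment as translations, up to a bounded multiple of $\delta$.

The element $u=[g,h]$ is non-trivial. By malnormality, $u$, $gug^{-1}$ and $huh^{-1}$ do not lie in a common elementary subgroup. They are commutators of words of length at most three in $g,h$. This proves (1) with $C_0=3c$.

For (2), compute $M\geq3$ bounding the number of elements of $G$ that move a given vertex of depth at most $c\delta$ by at most $c\delta$. Put $C_X=cM(1+\delta)$. Suppose that $d(x,y)>C_X(1+r)$, and let $p$ be a vertex in the middle third of $[x,y]$. The three elements above move $p$ by at most $c\delta$, so $p$ has depth at most $c\delta$. Hence two of the elements $[g,h^i]$, $0\le i\le M$, coincide. Then $g$ commutes with a non-zero power of $h$, and $\langle g,h\rangle$ is elementary, a contradiction.
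\end{proof}

\subsection{On white vertices: Effective compactness}

Let $R$ be a non-elementary subgroup of a torus $G$, given by a finite generating set $S$. We do not assume that $R$ is finitely presented. Let $\calQ$ be a finite family of tuples in $R$. We say that $(R,\calQ)$ is \define{rigid} if $R$ fixes a point whenever it acts isometrically on an $\R$-tree with elementary arc stabilisers and with every tuple of $\calQ$ elliptic.

Let $W$ be the finite set consisting of the entries of the tuples of $\calQ$ and the products of two entries of the same tuple. By Serre's lemma, the tuples are elliptic in an $\R$-tree if and only if the elements of $W$ are.

\begin{prop}\label{prop:rigid}
\begin{enumerate}[(1)]
\item Rigidity is semi-decidable.
\item Let $(R,\calQ)$ be rigid, let $G'$ be a torus with a peripheral structure and cusped space $X'$, and let $\tau$ be an integer. One can compute a finite list of maps $S\to G'$ that contains a conjugate of $\theta|_S$ for every isomorphism $\theta:G\to G'$ such that $\|\theta(g)\|\le\tau$ for all $g\in W$.
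\end{enumerate}
\end{prop}

\begin{proof}
Let $Z$ be the set of formal expressions built from the elements of $R$ with a binary symbol $m(\cdot,\cdot)$. Left multiplication extends to a free action of $R$ on $Z$. Let $o\in Z$ be the identity element of $R$. For an integer $C$ and $\varepsilon\geq0$, consider the following conditions on a function $d:Z\times Z\to\R$, where $p,q,p',q'$ range over $Z$.
\begin{enumerate}[(a)]
\item $d$ is an $R$-invariant pseudometric, $\max_{s\in S}d(o,so)=1$, and
\[d(p,m(p,q))=d(q,m(p,q))=\tfrac12d(p,q).\]
\item $d(p,q)+d(p',q')\le\max\{d(p,p')+d(q,q'),\,d(p,q')+d(q,p')\}+\varepsilon$.
\item $\max_{s\in S}d(p,sp)\geq1-\varepsilon$.
\item $d(o,g^2o)\le d(o,go)+\varepsilon$ for all $g\in W$.
\item For all $g,h\in R$ that generate a non-elementary subgroup,
\[d(p,q)\le C\big(\varepsilon+\max\{d(p,gp),d(p,hp),d(q,gq),d(q,hq)\}\big).\]
\end{enumerate}
By Lemma \ref{lem:cusp}(2), this is a recursively enumerable list of Boolean combinations of linear inequalities in the unknowns $d(p,q)$. Let $E_n(C)$ consist of the first $n$ of them, with $\varepsilon=1/n$. One can decide whether $E_n(C)$ has a real solution.

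\emph{Claim. If $(R,\calQ)$ is rigid, then for every $C$ some $E_n(C)$ has no solution.}

Suppose that they all have solutions. Each $d(p,q)$ is bounded by finitely many of the conditions (a). A diagonal argument therefore gives a function $d$ satisfying all the conditions with $\varepsilon=0$. Let $Y$ be the completion of the associated metric space. It is connected by (a) and $0$-hyperbolic by (b), so it is an $\R$-tree. By continuity, (c) and (e) hold for all points of $Y$. By (c), $R$ has no fixed point. By (d), the elements of $W$ are elliptic. By (e), any two elements fixing a common arc generate an elementary subgroup. Each non-trivial element lies in a unique maximal elementary subgroup, so arc stabilisers are elementary. This contradicts rigidity and proves the claim.

Now let $R$ act on a geodesic space, and let $x$ be a point with $\mu=\max_{s\in S}d(x,sx)>0$. Since $R$ acts freely on $Z$, there is an equivariant map from $Z$ to this space that sends $o$ to $x$, and each $m(p,q)$ to a midpoint of the images of $p$ and $q$. Pulling back the metric and dividing by $\mu$ gives a function satisfying (a).

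Suppose that $(R,\calQ)$ is not rigid, and apply this to an $\R$-tree that shows it. The infimum of $\mu$ over $x$ is positive, because $R$ contains a hyperbolic element. Choosing $x$ almost minimising and using Lemma \ref{lem:margulis}(1), we get a solution of $E_n(C_0)$ for any given $n$. So $(R,\calQ)$ is rigid if and only if some $E_n(C_0)$ has no solution. This proves (1).

For (2), find $n$ such that $E_n(C_{X'})$ has no solution, and put $D=n(1+2\delta+\tau)$, where $X'$ is $\delta$-hyperbolic. Let $R$ act on $X'$ through $\theta$, and choose $x$ so that $\mu$ is within $1$ of its infimum. Suppose that $\mu>D$. By \eqref{eq:stable} and Lemma \ref{lem:margulis}(2), conditions (b)--(e) hold with $\varepsilon=(1+2\delta+\tau)/\mu<1/n$, a contradiction. So $\mu\le D$. Since $\theta(R)$ is not parabolic, $x$ has depth at most $D$. Hence a conjugate of $\theta(S)$ lies in the ball of radius $3D+2$ about $1$ in $X'$, which is finite and computable.
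\end{proof}

\subsection{JSJ decompositions}

Let $G$ be a torus that does not have finite level, so that it is non-elementary, and let $\calH$ be a finite list of tuples. A \define{rigid splitting} of $(G,\calH)$ is a finite bipartite graph of finitely generated groups, with fundamental group $G$, such that the following hold.
\begin{enumerate}[(R1)]
\item The black vertex groups $P_b$ form a peripheral structure. The word ``parabolic'' will refer to this structure.
\item Edge groups are non-trivial, and black vertices with cyclic stabiliser are not leaves of the Bass--Serre tree.
\item Each non-parabolic tuple of $\calH$ has a specified conjugate in a white vertex group.
\item Each white vertex group $R_w$ is non-elementary, and $(R_w,\calQ_w)$ is rigid. Here $\calQ_w$ consists of generating tuples of the incident edge groups, and of the tuples specified in $R_w$ by (R3).
\end{enumerate}

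The group $G$ is one-ended, since it has an infinite finitely generated normal subgroup of infinite index. Let $J$ be its JSJ tree with respect to $\calP_0$ and $\calH$. The next lemma is essentially \cite[Proposition 2.11]{D}, which is also used in \cite{DT}.

\begin{lem}\label{lem:noQH}
The edge stabilisers of $J$ are transverse, and all its vertex stabilisers are universally elliptic.
\end{lem}

\begin{proof}
Suppose that $J$ has an edge. If the normal subgroup $K_G$ were elliptic, it would fix all of $J$. Then $K_G$, and hence $G$, would be elementary. So $K_G$ acts minimally and cocompactly, and edge stabilisers are transverse.

Suppose that $G_v$ is a surface vertex group. Its incident edge groups are cyclic and transverse, so they meet $K_G$ trivially. Then $K_G\cap G_v$ is a free factor of $K_G$, hence is finitely generated. It is also normal in $G_v$, with infinite cyclic quotient. This is impossible in a non-elementary surface group. So the white vertex groups are universally elliptic. A black vertex group is either conjugate to a member of $\calP_0$, or cyclic with a finite index subgroup in a white vertex group.
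\end{proof}

\begin{prop}\label{prop:split}
A rigid splitting of $(G,\calH)$ exists and can be computed.
\end{prop}

\begin{proof}
If a conjugate $P$ of a member of $\calP_0$ is not a black vertex stabiliser of $J$, then it fixes a unique vertex, which is white. Attach to that vertex a black leaf with stabiliser $P$. The resulting tree satisfies (R1), since its cyclic black vertex groups are maximal elementary and transverse. It satisfies (R2) since $J$ is minimal, and (R3) since the tuples of $\calH$ are elliptic.

The non-trivial intersections of $R_w$ with maximal parabolic subgroups are stabilisers of incident edges. If $(R_w,\calQ_w)$ were not rigid, Theorem \ref{thm:Rips} would therefore give a non-trivial elementary splitting of $R_w$ relative to $\calQ_w$. Refining our tree with it would give an admissible tree in which $R_w$ is not elliptic, contradicting Lemma \ref{lem:noQH}. So (R4) holds.

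To find a rigid splitting, enumerate the finite presentations of $G$ of the following shape, modelled on a finite connected bipartite graph with a spanning tree.
\begin{itemize}
\item For each black vertex $b$, there is a presentation of a subtorus $P_b$.
\item For each white vertex $w$, there are finitely many generators $S_w$ and finitely many relations among them.
\item For each edge $e=(w,b)$, there are a generator $t_e$ and relations $t_e^{-1}\ba_et_e=\ba_e^\flat$, where $\ba_e$ is a tuple of words in $S_w$ and $\ba^\flat_e$ is a tuple in $P_b$. We set $t_e=1$ on the spanning tree.
\end{itemize}
Every rigid splitting gives such a presentation. Indeed $G$ is finitely presented, so finitely many of the relations of the groups $R_w$ suffice. Conversely, given such a presentation, the subgroups $P_b$, $R_w=\langle S_w\rangle$ and $\langle\ba_e\rangle$ of $G$ form a graph of groups. Its fundamental group is $G$, because its relations hold in $G$ and include the given ones. Conditions (R1)--(R4) are semi-decidable by Lemma \ref{lem:cusp} and Proposition \ref{prop:rigid}(1).
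\end{proof}

\begin{lem}\label{lem:black}
Let $(G,\calH)$ and $(G',\calH')$ be given rigid splittings. Every isomorphism $(G,\calH)\to(G',\calH')$ induces a bijection between the conjugates of their black vertex groups.
\end{lem}

\begin{proof}
Identify $G$ with $G'$, and let $T,T'$ be the two Bass--Serre trees. By Lemma \ref{lem:periph} they have the same non-cyclic black stabilisers, and both are admissible for $\calP_0$ and $\calH$.

Edge groups have infinite index in white vertex groups. So deleting the black leaves of $T$ or $T'$ gives a tree without leaves, which is the minimal subtree. By (R2) it contains every edge at a cyclic black vertex. Recall also that if there is an equivariant map $T_1\to T_2$, then each edge stabiliser of the minimal subtree of $T_2$ contains an edge stabiliser of $T_1$.

By Lemma \ref{lem:noQH} there is an equivariant map $J\to T$. So each cyclic black stabiliser of $T$ contains an edge stabiliser of $J$, and is universally elliptic. Hence all black stabilisers and all edge stabilisers of $T$ are elliptic in $T'$. By (R4), so are the white stabilisers. Thus there is an equivariant map $T\to T'$.

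A cyclic black stabiliser of $T'$ therefore meets a black stabiliser of $T$ non-trivially. Both are maximal elementary, so they are equal. The converse follows by symmetry.
\end{proof}

\subsection{On black vertices, and completing the proof of Theorem \ref{thm:main}}

We may assume that $\chi(G)=\chi(G')$, that corresponding tuples have the same length, and that no tuple is trivial. By Lemmas \ref{lem:periph} and \ref{lem:cusp}, we can decide whether $G$ and $G'$ have finite level, since this means that they are elementary. If both do, apply Theorem \ref{thm:poly}(3). If only one does, they are not isomorphic.

Otherwise compute rigid splittings, with presentations as in the proof of Proposition \ref{prop:split}. Conjugate each parabolic tuple of $\calH$ or $\calH'$ into a black vertex group. Replace each non-parabolic tuple of $\calH$ by its specified conjugate.

By Lemma \ref{lem:black}, an isomorphism $(G,\calH)\to(G',\calH')$ sends each tuple of $\calQ_w$ to a parabolic tuple or to a conjugate of some $\bh'_i$. This gives a computable bound $\tau$ as in Proposition \ref{prop:rigid}(2), and so a finite list $L_w$ of maps $S_w\to G'$. Discard the maps that fail to preserve heights, or fail to satisfy the given relations among $S_w$.

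A \define{pattern} is a choice of $\rho_w\in L_w$ for each $w$, and of a bijection $b\mapsto b'$ between the black vertices, such that:
\begin{itemize}
\item for each edge $e=(w,b)$, the tuple $\rho_w(\ba_e)$ is non-trivial and conjugate into $P'_{b'}$;
\item for each non-parabolic $\bh_i$ in $R_w$, the tuple $\bh'_i$ is non-parabolic and conjugate to $\rho_w(\bh_i)$;
\item for each parabolic $\bh_i$ in $P_b$, the tuple $\bh'_i$ lies in $P'_{b'}$.
\end{itemize}
By Lemma \ref{lem:cusp} we can list the patterns. Fix one, and choose $u_e\in G'$ such that $\ba'_e=u_e^{-1}\rho_w(\ba_e)u_e$ lies in $P'_{b'}$. For each $b$, consider the following system between $P_b$ and $P'_{b'}$:
\begin{equation}\label{eq:black}
\theta_b(\ba^\flat_e)=c_e\,\ba'_e\,c_e^{-1}\quad(e\text{ at }b),\qquad
\theta_b(\bh_i)=\gamma_i\,\bh_i'\,\gamma_i^{-1}\quad(\bh_i\text{ in }P_b).
\end{equation}
A \define{realisation} of the pattern consists of solutions of all these systems, and of integers $p_v\in\chi(G')$ indexed by the vertices, such that
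\begin{equation}\label{eq:height}
\chi(t_e)=p_w+\chi(u_e)-\chi(c_e)-p_b\qquad\text{for every edge }e=(w,b).
\end{equation}
Condition \eqref{eq:height} involves only the profiles of the solutions. By Theorem \ref{thm:poly}(3) we can decide whether a realisation exists. If it does, we can find one by enumeration.

A realisation defines a homomorphism $\theta:G\to G'$ as follows. Choose $k_v\in G'$ of height $p_v$ at one vertex. Define the other $k_v$ by requiring $k_wu_ec_e^{-1}k_b^{-1}=1$ along the spanning tree. By \eqref{eq:height}, $\chi(k_v)=p_v$ for all $v$. Put
\begin{equation}\label{eq:glue}
\theta|_{S_w}=\ad{k_w}\circ\rho_w,\qquad \theta|_{P_b}=\ad{k_b}\circ\theta_b,\qquad \theta(t_e)=k_wu_ec_e^{-1}k_b^{-1}.
\end{equation}
The relations of $G$ are respected by \eqref{eq:black}, and heights are preserved by \eqref{eq:height}. Each $\bh_i$ is sent to a conjugate of $\bh'_i$.

\begin{lem}\label{lem:realise}
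Every isomorphism $(G,\calH)\to(G',\calH')$ arises from a realisation of a pattern. If one realisation of a pattern defines an isomorphism, then all of them do.
\end{lem}

\begin{proof}
Let $\theta$ be an isomorphism. The lists $L_w$ and Lemma \ref{lem:black} give a pattern, elements $k_v$, and isomorphisms $\theta_b$ satisfying the first two formulas of \eqref{eq:glue}. Define $c_e$ by the third. Then $c_e$ conjugates the non-trivial tuple $\ba'_e$ to $\theta_b(\ba_e^\flat)$, so $c_e\in P'_{b'}$ by malnormality. In the same way the $\gamma_i$ lie in $P'_{b'}$. Finally \eqref{eq:height} holds with $p_v=\chi(k_v)$.

Let $(\hat\theta_b,\hat c_e)$ come from another realisation of the same pattern, defining $\hat\theta$. Put $\alpha_b=\theta_b^{-1}\circ\hat\theta_b$ and $d_e=\theta_b^{-1}(\hat c_ec_e^{-1})$. Then $\alpha_b(\ba_e^\flat)=d_e\ba_e^\flat d_e^{-1}$. So the identity maps of the $R_w$, the automorphisms $\alpha_b$, and the substitutions $t_e\mapsto t_ed_e^{-1}$ in the Bass group define an automorphism of the graph of groups \cite{Bas}. Let $\alpha$ be the induced automorphism of the group $G$. Since $u_ec_e^{-1}\theta_b(d_e^{-1})=u_e\hat c_e^{-1}$, the maps $\hat\theta$ and $\theta\circ\alpha$ agree up to conjugation. So $\hat\theta$ is bijective.
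\end{proof}

It remains to test one homomorphism $\theta$ for each pattern that has a realisation. Since $\theta$ preserves heights and $\chi(G)=\chi(G')$, it is bijective if and only if its restriction $K_G\to K_{G'}$ is. If $\bx$ generates $K_G$, this holds if and only if some isomorphism $K_G\to K_{G'}$ sends $\bx$ to a conjugate of $\theta(\bx)$. Theorem \ref{thm:DG} decides this, and Theorem \ref{thm:main} follows. \qed

\section{Polynomially growing automorphisms}\label{sec:poly}

We now prove Theorem \ref{thm:poly}.

\subsection{Standard trees}

We call a vertex of a tree cyclic, flat or Seifert if its stabiliser is. A \define{$1$-standard tree} for $G$ is a minimal small tree with periodic vertex stabilisers that is either a point, or has the following properties. Every edge has flat stabiliser and joins a Seifert vertex to a flat vertex, and
\begin{enumerate}[(a)]
\item distinct edges at a Seifert vertex have non-commensurable stabilisers;
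\item distinct neighbours of a flat vertex have distinct central slopes.
\end{enumerate}

Now let $m\geq1$. A slope of a non-cyclic torus $V\in\calL_m$ is \define{low} if it is carried by a non-cyclic subtorus of $V$ that belongs to $\calL_{m-1}$. Otherwise it is \define{high}. (These terms depend on $m$.) An \define{$(m+1)$-standard tree} for $G$ is a minimal thin tree with vertex stabilisers in $\calL_m$, with an invariant orientation, such that for each edge $e$, of slope $\sigma$:
\begin{enumerate}[(i)]
\item the terminal vertex of $e$ is not cyclic, $\sigma$ is high in its stabiliser, and $e$ is the only edge of slope $\sigma$ at this vertex;
\item the initial vertex of $e$ is cyclic, or $\sigma$ is low in its stabiliser.
\end{enumerate}

\begin{prop}\label{prop:unique}
Let $n\geq1$, and let $T$ be an $n$-standard tree for $G$.
\begin{enumerate}[(1)]
\item The fixed set of each non-trivial element is bounded. Hyperbolic elements have cyclic centralisers.
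\item Every non-cyclic subtorus of $G$ that belongs to $\calL_{n-1}$ is elliptic.
\item If $T'$ is an $n$-standard tree for $G'$, every isomorphism $\theta:G\to G'$ induces a unique $\theta$-equivariant isomorphism $f_\theta:T\to T'$. It preserves the orientation when $n\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $n=1$. By (a), each edge stabiliser at a Seifert vertex $v$ contains the centre of $G_v$. By (a) and Lemma \ref{lem:basic}(1), the intersection of two of them has trivial fibre. So (a) alone implies:
\begin{equation}\tag{$*$}\label{eq:star}
\text{a non-trivial element fixing two edges at $v$ has the central slope of $G_v$.}
\end{equation}
By (b), a segment fixed by a non-trivial element therefore has at most one interior Seifert vertex.

Let $n=m+1\geq2$. The edges of a given slope form a subtree. By (i) it is a star whose edges point away from the centre. The fixed set of a non-trivial element is at most a point, or is contained in such a star.

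In both cases fixed sets are bounded. So the centraliser of a hyperbolic element acts faithfully on its axis, by translations.

(2) Let $H$ be non-cyclic and periodic, with a transverse central element $z$. By (1), $z$ is elliptic. The group $H$ preserves the bounded fixed set of $z$, so it is elliptic. This settles the case $n=1$.

Let $n=m+1$, and let $H$ have level $k$ with $1\le k\le m$. By induction on $k$, each member of the family in Lemma \ref{lem:chain} fixes a vertex. This vertex is unique because $T$ is thin. Suppose that two members share a transverse element, of slope $\sigma$, and fix distinct vertices. Both vertices lie in the star of $\sigma$, so one of them is the terminal vertex of an edge of slope $\sigma$. But $\sigma$ is low at both, which contradicts (i). So all members fix the same vertex, and so does $H$.

(3) If $T$ is a point then $G\in\calL_{n-1}$, and $T'$ is a point too. Otherwise, it suffices to describe $T$ in terms of $(G,\chi)$.

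Let $n=1$. By (2), the Seifert vertices correspond bijectively to the maximal Seifert subtori. By \eqref{eq:star}, a flat subtorus fixes no segment with an interior Seifert vertex. Each flat vertex has at least two neighbours, by minimality. So the flat vertices correspond bijectively to the commensurability classes of flat subtori that are represented in at least two maximal Seifert subtori. A flat vertex is adjacent to exactly those Seifert vertices in which its class is represented.

Let $n=m+1$. By (2), the non-cyclic vertices correspond bijectively to the maximal non-cyclic subtori in $\calL_m$. By minimality, $\sigma$ is the slope of an edge if and only if at least two of these subtori carry it. The leaves of its star are those in which $\sigma$ is high. The centre is the one in which $\sigma$ is low, if there is one, and is a cyclic vertex otherwise. Each cyclic vertex is the centre of exactly one star.
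\end{proof}

In the next proof we use the following move. Let $\sigma$ be the slope of a cyclic edge at a vertex $v$. To \define{pull $\sigma$ out of $v$}, create a new vertex $(v,\sigma)$, join it to $v$ by a new edge, and reattach to it all cyclic edges of slope $\sigma$ at $v$. Done equivariantly, this gives a tree. The new vertex and the new edge have stabiliser $N_{G_v}(\sigma)$.

\begin{prop}\label{prop:exist}
For $n\geq1$, every torus in $\calL_n$ has an $n$-standard tree.
\end{prop}

\begin{proof}
\emph{The case $n=1$.} We may assume that $G$ is not periodic. Start from a small tree with periodic vertex stabilisers. Pull the slopes of all cyclic edges out of the flat vertices, and all non-central ones out of the Seifert vertices. The new edges are flat by Lemma \ref{lem:basic}(2). Now all cyclic edges at any vertex have the same slope. Collapse the cyclic edges. The stabiliser of a collapsed subtree is a subtorus that preserves a slope, so it is periodic. We obtain a tree with periodic vertex stabilisers and flat edge stabilisers.

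Next take the tree of cylinders for commensurability \cite{GL11}. A cylinder is the subtree formed by the edges whose stabilisers lie in a given commensurability class. The new tree is the incidence graph of the cylinders and of the vertices lying in at least two cylinders. The former have flat, pairwise non-commensurable stabilisers, by Lemma \ref{lem:basic}(1). The latter are Seifert. So (a) holds, and hence so does \eqref{eq:star}.

For a slope $\sigma$, let $Y_\sigma$ be the union of the edges at the Seifert vertices of central slope $\sigma$. An element of slope $\sigma$ fixes the segment between any two such vertices. So $Y_\sigma$ is connected, by \eqref{eq:star}. Each edge lies in exactly one $Y_\sigma$. Replacing each non-empty $Y_\sigma$ by the cone on its flat vertices therefore gives a tree, again with flat edge stabilisers. The cone point has stabiliser $N_G(\sigma)$, which is thus a Seifert subtorus. Now (a) and (b) hold, and we pass to the minimal subtree.

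\emph{The case $n=m+1\geq2$}, by induction on $n$. Start from a thin tree with vertex stabilisers in $\calL_m$. Pull every high edge slope $\sigma$ out of every non-cyclic vertex $v$. The group $N_{G_v}(\sigma)$ is cyclic, since otherwise a flat subtorus of $G_v$ would carry $\sigma$. Orient the new edge towards $v$, and collapse all the old edges. The result is a thin tree whose vertices are the components $Y$ of the complement of the open new edges.

We first show that $G_Y\in\calL_m$. At a non-cyclic vertex $v$ of $Y$, all edges of $Y$ have low slopes. By Proposition \ref{prop:unique}(2), their stabilisers are elliptic in the $m$-standard tree of $G_v$. So we may refine $Y$ with these trees. We get a $G_Y$-tree with vertex stabilisers in $\calL_{m-1}$, which is small if $m=1$ and thin if $m\geq2$.

We check (i) for the new edge from $(v,\sigma)$ to $v\in Y$. No edge of $Y$ at $v$ has slope $\sigma$. So $v$ is the only vertex of $Y$ whose stabiliser carries $\sigma$, and no other new edge of slope $\sigma$ meets $Y$. Suppose that a non-cyclic subtorus $B\le G_Y$ in $\calL_{m-1}$ carries $\sigma$. If $B$ is elliptic in $Y$, it fixes $v$. Otherwise, the subtree given by Lemma \ref{lem:sub} contains a fixed point of every elliptic element of $B$, so it contains $v$. Then $B\cap G_v$ carries both $\sigma$ and the slope of an edge of $Y$ at $v$. In both cases $B\cap G_v$ is a non-cyclic subtorus in $\calL_{m-1}$ that carries $\sigma$. This is impossible, since $\sigma$ is high in $G_v$.

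We check (ii). Let $Y$ contain $(v,\sigma)$, and suppose that $G_Y$ is not cyclic. If $Y$ has a non-cyclic vertex, then one closest to $(v,\sigma)$ is reached by an edge of $Y$ of slope $\sigma$. So $\sigma$ is low at that vertex, and hence in $G_Y$. If all vertices of $Y$ are cyclic, then $G_Y$ is periodic, and again $\sigma$ is low. Finally, pass to the minimal subtree.
\end{proof}

\subsection{Polynomial growth implies finite level}

\begin{lem}\label{lem:power}
Let $G$ be a torus, $k\geq1$, and $G_1=\chi^{-1}(k\Z)$. If $G_1\in\calL_m$, then $G\in\calL_m$.
\end{lem}

\begin{proof}
Let $m=0$. If the fibre is cyclic there is nothing to prove. Otherwise the centre of $G_1$ is a transverse cyclic normal subgroup of $G$, so it is central in $G$.

If $m\geq1$, then $G$ acts on the $m$-standard tree of $G_1$, without inversions, by Proposition \ref{prop:unique}(3). The fibres of the stabilisers are unchanged. By induction, the vertex stabilisers in $G$ belong to $\calL_{m-1}$.
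\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}(1)]
Let $K$ be the fibre and $\alpha$ the monodromy. By Lemma \ref{lem:power} we may replace $\alpha$ by a power. We argue by induction on the number of factors in a Grushko decomposition of $K$. If $K$ is trivial or cyclic, the level is $0$.

Suppose that $K$ is one-ended. A power of $\alpha$ preserves a cyclic splitting of $K$, possibly trivial, and acts on each vertex group either as an inner automorphism or as a pseudo-Anosov mapping class. This splitting is the JSJ decomposition refined along Nielsen--Thurston reducing curves (see \cite{Le} and \cite[\S2.4.2]{DK}). The vertex groups are quasiconvex, so polynomial growth excludes pseudo-Anosov pieces. Hence $G\in\calL_1$.

Otherwise, take a maximal proper $\alpha$-invariant free factor system. Relative to it, $\alpha$ is irreducible. By \cite[Section 8]{FM}, $\alpha$ is represented by an irreducible simplicial train track map on the tree of a non-trivial free splitting of $K$. If the stretch factor exceeded $1$, the translation length of some element would grow exponentially, and so would its conjugacy length. So the stretch factor is $1$, and the map is an automorphism of the tree. After subdivision we have a thin $G$-tree. The fibres of its vertex stabilisers are proper free factors of $K$, and the induction hypothesis applies to them.
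\end{proof}

\subsection{Systems between periodic tori}

\begin{prop}\label{prop:base}
There is an algorithm that solves all systems between periodic tori $V,V'$.
\end{prop}

\begin{proof}
Suppose first that the tori are flat, and write their elements as $w^xt^y$, where $w$ generates the fibre. Multiplication, heights, and the powers of a fixed element are Presburger definable in these coordinates. An isomorphism has the form $w\mapsto w'^{\pm1}$, $t\mapsto w'^kt'$, and the image of a fixed element is a fixed word in these two images. So the whole system can be written in Presburger arithmetic. The same holds for cyclic tori.

Now let $V,V'$ be Seifert. Choose central elements $z,z'$ of the same height $N>0$. Every isomorphism sends $z$ to $z'$. The quotient $\bar V=V/\langle z\rangle$ contains the fibre with finite index, so it is hyperbolic. The height induces $\bar\chi:\bar V\to\Z/N$, and $g\mapsto(\bar g,\chi(g))$ identifies $V$ with
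\begin{equation}\label{eq:fibreprod}
\{(x,h)\in\bar V\times\Z\ :\ \bar\chi(x)=h \bmod N\}.
\end{equation}
The same holds for $V'$. So the isomorphisms of tori $V\to V'$ correspond to the group isomorphisms $\bar V\to\bar V'$ that preserve $\bar\chi$.

Project the system to the quotients, and let $\calS_1$ be the set of its solutions $(\theta,(\gamma_i))$ in which $\theta$ preserves $\bar\chi$. It suffices to compute the image $\Omega$ of $\calS_1$ in $(\Z/N)^I\times\prod\bar A'$, given by the $\bar\chi(\gamma_i)$ and the values of the twist conditions. Indeed, by \eqref{eq:fibreprod}, integers $h_i$ and elements $b\in A'$ form a profile if and only if the following hold:
\begin{itemize}
\item their image lies in $\Omega$;
\item $\chi(a)=h_i+\chi(a')-h_j$ for every equation, including those that are part of a twist condition;
\item $\chi(b)=h_j-h_i$ for every twist condition.
\end{itemize}

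If $\bar A'$ is finite, the requirement $\gamma_i^{-1}\gamma_j\in\bar A'$ is a finite disjunction of equations $\theta(1)=\gamma_i\,b\,\gamma_j^{-1}$. Treating each case separately, we may assume that all the groups $\bar A'$ are infinite. They then have finite index in their centralisers, since they are abelian and $\bar V'$ is hyperbolic.

Let $\calS\supset\calS_1$ be the solution set obtained by dropping the requirements $\gamma_i^{-1}\gamma_j\in\bar A'$ and the preservation of $\bar\chi$. Let $\Gamma$ be the set of all $(\alpha,(c_i))\in\Aut(\bar V)\times\bar V^I$ such that $\alpha(a)=c_iac_j^{-1}$ for each equation $\theta(a)=\gamma_ia'\gamma_j^{-1}$ defining $\calS$. The formula
\[
(\theta,(\gamma_i))\cdot(\alpha,(c_i))=(\theta\circ\alpha,\ (\theta(c_i)\gamma_i))
\]
makes $\Gamma$ a group, which acts simply transitively on $\calS$ if $\calS\ne\emptyset$. By Remark \ref{rem:elim}, $\Gamma$ is an extension of an automorphism group as in Theorem \ref{thm:DG} by a product of centralisers of tuples. So we can compute generators of $\Gamma$. By the same theorem we can decide whether $\calS$ is empty, and find an element if it is not.

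Suppose that $\calS\neq\emptyset$. For each twist condition, $\ba\mapsto\ba'$ then defines an isomorphism $\iota$ from a subgroup $\bar A\le\bar V$ onto $\bar A'$. On $\calS$, the element $\gamma_i^{-1}\gamma_j$ centralises $\bar A'$. Acting by $(\alpha,(c_i))$ multiplies it on the left by
\[
\gamma_i^{-1}\theta(c_i^{-1}c_j)\gamma_i .
\]
This factor lies in $\bar A'$ if and only if $c_i^{-1}c_j\in\bar A$, and in that case it equals $\iota(c_i^{-1}c_j)$.

Let $\Gamma_1\le\Gamma$ be the subgroup on which $\alpha$ preserves $\bar\chi$ and $c_i^{-1}c_j\in\bar A$ for every twist condition. By the above, two elements of $\calS$ are in the same $\Gamma_1$-orbit if and only if they give the same homomorphism $\bar\chi\circ\theta$ and the same cosets $\bar A'\gamma_i^{-1}\gamma_j$. So there are finitely many orbits, and $\calS_1$ is empty or is one of them.

Thus $\Gamma_1$ has finite index in $\Gamma$, and membership in it is decidable. From its Schreier graph we compute coset representatives and generators of $\Gamma_1$, and an element of $\calS_1$ if there is one. Finally, $\Gamma_1$ acts on $\Omega$ by translations, through the homomorphism with components $\bar\chi(c_i)$ and $\iota(c_i^{-1}c_j)$. So $\Omega$ is empty or is a computable coset of a computable subgroup.
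\end{proof}

\subsection{Computing with standard trees}

A \define{certificate of level $0$} for a torus $G$ is a transverse central element. For $n\geq1$, a \define{certificate of level $n$} is a decomposition of $G$ as a finite graph of tori, with at least one edge, whose Bass--Serre tree is $n$-standard, together with certificates of levels less than $n$ for the vertex groups. By Propositions \ref{prop:unique} and \ref{prop:exist}, $G$ has such a certificate if and only if its level is exactly $n$. We prove two statements together, by induction on $n$.
\begin{itemize}
\item[$(A_n)$] Certificates of level at most $n$ can be recognised.
\item[$(B_n)$] Systems between tori with certificates of level at most $n$ can be solved.
\end{itemize}
The algorithms are uniform in $n$. Candidate certificates, including the isomorphism with $G$ and its inverse, can be enumerated. So parts (2) and (3) of Theorem \ref{thm:poly} will follow. Statement $(A_0)$ is clear, and $(B_0)$ is Proposition \ref{prop:base}. From now on let $n\geq1$, and assume $(A_{n-1})$ and $(B_{n-1})$.

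Membership in a cyclic or flat subtorus is decidable, since heights reduce it to membership in a cyclic subgroup of the fibre. So we can compute reduced forms in the graph of groups of a small tree. Hence we can compute geodesics, translation lengths, axes, and a fixed vertex of any elliptic element.

\begin{remark}\label{rem:conj}
Let $V$ have level less than $n$, and let $g,g'\in V$. We can compute the set of heights of the elements $k$ with $g=kg'k^{-1}$, and in particular decide whether there are any. Indeed, let $\bx$ generate $V$, and solve the system $\theta(\bx)=\gamma_0\bx\gamma_0^{-1}$, $\theta(g)=\gamma_1g'\gamma_1^{-1}$. The elements $k$ are the products $\gamma_0^{-1}\gamma_1$.
\end{remark}

\begin{lem}
Statement $(A_n)$ holds.
\end{lem}

\begin{proof}
A height-preserving map from a cyclic torus is injective. One from a flat torus is injective if and only if it is non-trivial on the fibre. Minimality means that the tree has no leaf, which is a question of membership in edge groups.

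Let $n=1$, and let $z$ be the given central element of a Seifert vertex group $V$. Condition (a) says that the incident edge groups contain $z$, and that their images in the hyperbolic group $V/\langle z\rangle$ are pairwise non-conjugate maximal virtually cyclic subgroups. This is decidable. Flat vertices have finite valence, so (b) is a finite check.

Let $n=m+1$. By Proposition \ref{prop:unique}(2), the slope of $s$ is high in a non-cyclic $V\in\calL_m$ if and only if $V$ has level $m$ and $s$ is hyperbolic in its standard tree. Here we use that every cyclic vertex of that tree has a non-cyclic neighbour. So we can check that the edge slopes are high or low as required. Once this is done, the last clause of (i) says that the generators of positive height of the incoming edge groups at $V$ generate their own centralisers and are pairwise non-conjugate. These centralisers are cyclic, so Remark \ref{rem:conj} decides both properties.
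\end{proof}

Let $G,G'$ have certificates of level $n$, with trees $T,T'$.

\begin{lem}\label{lem:centre}
\begin{enumerate}[(1)]
\item To each non-trivial elliptic element $g$ one can computably assign a vertex $o(g)$, in such a way that $o(\theta(g))=f_\theta(o(g))$ for every isomorphism $\theta$. In particular, the centraliser of $g$ fixes $o(g)$.
\item Given edges $e$ of $T$ and $e'$ of $T'$, one can compute a finite list of isomorphisms $G_e\to G'_{e'}$ that contains, up to inner automorphisms of $G'_{e'}$, the restriction of every $\theta$ with $f_\theta(e)=e'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n\geq2$. If $g$ fixes an edge, let $o(g)$ be the centre of the star of its slope. Otherwise let $o(g)$ be its unique fixed vertex. To compute it, find a fixed vertex $v$, and test whether $g$ is conjugate in $G_v$ into an incident edge group. Each edge group has at most one element of height $\chi(g)$, so Remark \ref{rem:conj} applies. Part (2) is clear, since there is at most one isomorphism between two cyclic tori.

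Let $n=1$. If $g$ fixes a Seifert vertex and has its central slope, let $o(g)$ be that vertex. If not, let $o(g)$ be the flat vertex fixed by $g$, if there is one. Otherwise let $o(g)$ be the only vertex fixed by $g$. These vertices are unique by \eqref{eq:star} and (b).

To compute $o(g)$, start at a fixed vertex. If it is Seifert and $g$ does not have its central slope, test in the hyperbolic quotient whether $g$ is conjugate into an incident edge group. If so, move to the adjacent flat vertex fixed by $g$. When $g$ fixes a flat vertex, \eqref{eq:star} shows that $o(g)$ is that vertex or one of its finitely many neighbours.

For (2), choose central elements $z,z'$ of the same non-zero height at the Seifert ends of $e,e'$. They lie in $G_e$ and $G'_{e'}$, and $\theta(z)=z'$. The restriction of $\theta$ has the form $w\mapsto w'^{\pm1}$, $t\mapsto w'^kt'$. If $G_e$ is abelian, then $k$ is determined by the sign and by $\theta(z)=z'$. If $G_e$ is the Klein bottle group, only the parity of $k$ matters up to inner automorphisms.
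\end{proof}

\subsection{Passing to vertex groups, and completing the proof of Theorem \ref{thm:poly}}

It remains to prove $(B_n)$. Tori of different levels are not isomorphic, so we consider a system between $G$ and $G'$ as above. To \define{anchor} an unknown $\gamma_i$ at a pair of vertices $(x_i,x'_i)$ of $T$ and $T'$ is to add the requirement
\[
f_\theta(x_i)=\gamma_ix'_i .
\]
A system is \define{anchored} if all its unknowns are anchored, and if in each twist condition $\gamma_i$ and $\gamma_j$ have the same anchor $(x,x')$, with $\ba$ fixing $x$ and $\ba'$ fixing $x'$.

\begin{lem}\label{lem:anchor}
Solving a system reduces to solving finitely many anchored systems.
\end{lem}

\begin{proof}
If the system requires $\theta(g)$ to be conjugate to $g'$, we may assume that $g$ and $g'$ are both trivial, both non-trivial and elliptic, or both hyperbolic. Otherwise there is no solution. Likewise, in corresponding tuples we may assume that the same pairs of entries commute.

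Consider a twist condition. Let $s'$ be a transverse entry of $\ba'$, and $s$ the corresponding entry of $\ba$. If $s'$ is hyperbolic, then $\chi$ is injective on its centraliser. Given the equations of the twist condition, $\gamma_i^{-1}\gamma_j$ lies in this centraliser. So it belongs to $A'$ if and only if its height belongs to $\chi(A')$, and it is determined by its height. We keep the equations, delete the requirement $\gamma_i^{-1}\gamma_j\in A'$, and impose it afterwards on the profiles.

If $s'$ is elliptic, introduce two new unknowns, with equations $\theta(1)=\gamma_i\gamma_{i^*}^{-1}$ and $\theta(1)=\gamma_j\gamma_{j^*}^{-1}$. Transfer the twist condition to them, and anchor both at $(o(s),o(s'))$. By Lemma \ref{lem:centre}(1) this loses no solution, and $\ba$ and $\ba'$ fix these vertices.

If $\gamma_i$ is anchored at $(x_i,x_i')$ and $\theta(a)=\gamma_ia'\gamma_j^{-1}$, then anchoring $\gamma_j$ at $(a^{-1}x_i,a'^{-1}x_i')$ loses no solution. The same holds with the roles of $i$ and $j$ exchanged, on inverting the equation. So we can anchor the remaining unknowns in every component of the graph of the system that has an anchored unknown. By Remark \ref{rem:elim}, each other component reduces to a condition $\theta(\bh)=\gamma\bh'\gamma^{-1}$ in a single unknown $\gamma$. There are four cases.
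\begin{itemize}
\item The tuple $\bh$ is trivial. Then $\gamma$ is arbitrary. Delete it, and let its height range over $\chi(G')$.
\item Some entry $h$ is non-trivial and elliptic. Anchor $\gamma$ at $(o(h),o(h'))$.
\item Two hyperbolic entries $h_1,h_2$ do not commute. Their axes share no ray, since otherwise their commutator would fix a ray. So the axis of $h_2$ projects to a finite segment of the oriented axis of $h_1$. Let $x$ be the first vertex of this segment. Define $x'$ in the same way, and anchor $\gamma$ at $(x,x')$.
\item The entries commute and some entry $h$ is hyperbolic. Fix a vertex $x$ on its axis. Then $\gamma^{-1}f_\theta(x)$ lies on the axis of $h'$, and replacing $\gamma$ by $\gamma h'^k$ preserves the set of solutions. Anchor $\gamma$ at $(x,x')$, for each $x'$ in a finite fundamental domain of this axis in turn. Then take the union of the sets of profiles, and add all multiples of $\chi(h')$ to the coordinate $\chi(\gamma)$.\qedhere
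\end{itemize}
\end{proof}

\begin{lem}\label{lem:vertex}
Anchored systems can be solved.
\end{lem}

\begin{proof}
Lift a spanning tree of $G\backslash T$ to $T$. Let $\tilde v$ be the lift of a vertex $v$, and $G_v$ its stabiliser. For each edge $e$ from $v$ to $w$, taken with either direction, choose $t_e\in G$ such that $[\tilde v,t_e\tilde w]$ is a lift of $e$. We arrange that $t_{\bar e}=t_e^{-1}$, and that $t_e=1$ on the spanning tree. Let $G_e\le G_v$ be the stabiliser of this lift, so that $G_{\bar e}=t_e^{-1}G_et_e$. Do the same for $G'$.

Write $x_i=u_i\tilde v_i$ and $x'_i=u_i'\tilde v_i'$, with the same choices for the two unknowns of a twist condition. The change of unknown $\gamma_i\mapsto\theta(u_i)^{-1}\gamma_iu'_i$ preserves the form of the system, and translates profiles by a known vector. So we may assume that $\gamma_i$ is anchored at $(\tilde v_i,\tilde v'_i)$.

\emph{Step 1: isomorphisms.} Let $\theta$ be an isomorphism. The map $f_\theta$ induces an isomorphism of quotient graphs, which we write $v\mapsto v'$, $e\mapsto e'$. There are finitely many possibilities, and we fix one that sends each $v_i$ to $v'_i$. Choose $k_v\in G'$ with $f_\theta(\tilde v)=k_v\tilde v'$, and put $\theta_v=\ad{k_v^{-1}}\circ\theta|_{G_v}$. As usual \cite{Bas}, for each edge $e$ from $v$ to $w$ there are $c_e\in G'_{v'}$ and an isomorphism $\theta_e:G_e\to G'_{e'}$ such that
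\begin{align}
k_v^{-1}\,\theta(t_e)\,k_w&=c_e\,t_{e'}\,c_{\bar e}^{-1},\label{eq:stableletter}\\
\theta_v(a)&=c_e\,\theta_e(a)\,c_e^{-1}\qquad(a\in G_e).\label{eq:edge}
\end{align}
The maps $\theta_e$ and $\theta_{\bar e}$ correspond under conjugation by $t_e$ and $t_{e'}$. Multiplying $c_e$ and $c_{\bar e}$ on the right by corresponding elements of the edge groups changes $\theta_e$ by an arbitrary inner automorphism. By Lemma \ref{lem:centre}(2) we may therefore fix the maps $\theta_e$, at the cost of finitely many cases. With $p_v=\chi(k_v)\in\chi(G')$, equation \eqref{eq:stableletter} gives
\begin{equation}\label{eq:potential}
\chi(t_e)-p_v+p_w=\chi(c_e)+\chi(t_{e'})-\chi(c_{\bar e}).
\end{equation}
Conversely, let isomorphisms $\theta_v$, elements $c_e$, and integers $p_v\in\chi(G')$ satisfy \eqref{eq:edge} and \eqref{eq:potential}. Choose $k_v$ of height $p_v$ at one vertex, and define the others by \eqref{eq:stableletter} along the spanning tree. This gives an isomorphism of tori $\theta$ with these data.

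The anchors say that $\gamma_i=k_{v_i}\delta_i$ with $\delta_i\in G'_{v'_i}$. Then $\chi(\gamma_i)=p_{v_i}+\chi(\delta_i)$. A twist condition on $\theta,\gamma_i,\gamma_j$ becomes the same twist condition on $\theta_{v_i},\delta_i,\delta_j$, with the same value.

\emph{Step 2: equations.} An equation $\theta(a)=\gamma_ia'\gamma_j^{-1}$ becomes
\begin{equation}\label{eq:path}
k_{v_i}^{-1}\theta(a)k_{v_j}=\delta_i\,a'\,\delta_j^{-1}.
\end{equation}
Write $a=a_0t_{e_1}a_1\cdots t_{e_\ell}a_\ell$ in reduced form along the geodesic $[\tilde v_i,a\tilde v_j]$, with $a_r$ in the vertex group $G_{w_r}$. By \eqref{eq:stableletter}, the left side of \eqref{eq:path} has reduced form
\[
\big(\theta_{w_0}(a_0)c_{e_1}\big)\,t_{e'_1}\,\big(c_{\bar e_1}^{-1}\theta_{w_1}(a_1)c_{e_2}\big)\,t_{e_2'}\cdots t_{e'_\ell}\,\big(c_{\bar e_\ell}^{-1}\theta_{w_\ell}(a_\ell)\big).
\]
So there is no solution in the present case unless $a'$ has a reduced form $a'_0t_{e'_1}a'_1\cdots t_{e'_\ell}a'_\ell$ along $[\tilde v'_i,a'\tilde v'_j]$ with this sequence of edges. Two reduced forms represent the same element exactly when they differ by moving elements of the edge groups across the letters $t_{e'_r}$. Hence \eqref{eq:path} holds if and only if there are $b_r\in G'_{e'_r}$, for $1\le r\le \ell$, such that
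\begin{equation}\label{eq:syllable}
\theta_{w_r}(a_r)=\eta_r\,a'_r\,\xi_{r+1}^{-1}\qquad(0\le r\le\ell),
\end{equation}
where $\eta_0=\delta_i$, $\xi_{\ell+1}=\delta_j$, and
\begin{equation}\label{eq:twist}
\xi_r=c_{e_r}b_r,\qquad \eta_r=c_{\bar e_r}\,t_{e'_r}^{-1}b_rt_{e'_r}\qquad(1\le r\le\ell).
\end{equation}

Take the $\xi_r$ and $\eta_r$ as new unknowns. Suppose that $G'_{e'_r}$ is abelian. In view of \eqref{eq:edge}, the existence of $b_r$ satisfying \eqref{eq:twist} amounts to a twist condition on $(c_{e_r},\xi_r)$, a twist condition on $(c_{\bar e_r},\eta_r)$, and the requirement that their values have equal coordinates in corresponding bases. If $G'_{e'_r}$ is the Klein bottle group, write $b_r=b_r^0\epsilon_r$, with $b^0_r$ in the abelian subgroup of index two and $\epsilon_r$ one of two coset representatives. Treat each choice of $\epsilon_r$ as a separate case, absorb it into the constants $a'_{r-1}$ and $a'_r$, and argue in the same way with $b_r^0$.

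\emph{Step 3: conclusion.} In each of finitely many cases, we now have one system between $G_v$ and $G'_{v'}$ for each vertex $v$. Its unknowns are $\theta_v$ and those $c_e,\delta_i,\xi_r,\eta_r$ that lie in $G'_{v'}$. It consists of \eqref{eq:edge} for generators of the edge groups, of the equations \eqref{eq:syllable}, and of the twist conditions from Steps 1 and 2.

The systems at different vertices share no unknown. They are coupled only by \eqref{eq:potential} and by the equalities between values of twist conditions. These are linear conditions on their profiles and on the $p_v$. The profile of the original system is a linear function of the same data. The vertex groups have level less than $n$, so we can solve the vertex systems by $(B_{n-1})$. Imposing the linear conditions, projecting, and taking the union over all cases gives the required formula.
\end{proof}

Lemmas \ref{lem:anchor} and \ref{lem:vertex} prove $(B_n)$. This completes the proof of Theorem \ref{thm:poly}, and so of Theorems \ref{thm:main}, \ref{thm:A} and \ref{thm:B}. \qed

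\end{document}
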